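# A Behrend-Type Upper Bound on Distance Preservers

Claude

*Autonomous unpublished manuscript*

## Abstract

A distance preserver for $p$ vertex pairs in an $n$-vertex unweighted graph is a subgraph in which all $p$ distances are unchanged. We prove that in an undirected graph, any $p=n^{2-\varepsilon}\ge n$ pairs have a preserver with $p\cdot n^{\varepsilon^2/3+o(1)}$ edges. The previous bound, due to Bodwin and Vassilevska Williams, was $O(p\cdot n^{\varepsilon/3})$. The quadratic dependence on $\varepsilon$ is optimal: as $\varepsilon\to0$ our exponent is $(1/4+o(1))\varepsilon^2$, while the Behrend-type graphs of Coppersmith and Elkin require $(1/8-o(1))\varepsilon^2$.

The method also applies to directed graphs and to fewer pairs. For example, $n$ pairs in a directed unweighted graph need only $n^{13/10+o(1)}$ edges. The previous bounds were $O(n^{3/2})$ for directed graphs and $O(n^{4/3})$ for undirected graphs. We also obtain sparser pairwise additive $+4$ spanners.

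## 1 Introduction

Consider an unweighted graph $G$ on $n$ vertices, together with a set $P$ of $p$ *demand pairs*. A *distance preserver* of $(G,P)$ is a subgraph $H$ with $\operatorname{dist}_H(s,t)=\operatorname{dist}_G(s,t)$ for all $(s,t)\in P$. The basic extremal question is how many edges such a subgraph needs in the worst case.

Coppersmith and Elkin [CE06] posed this question and proved the upper bound $O(\min\{n+n^{1/2}p,\ np^{1/2}\})$ for undirected graphs. Using lattice points in convex position, they also proved the lower bound
$$\Omega\big(n^{2j/(j^2+1)}\,p^{\,j(j-1)/(j^2+1)}\big)\qquad\text{for every integer } j\ge2. \tag{1}$$
Bodwin and Vassilevska Williams [BVW21] improved the upper bound to $O(n^{2/3}p^{2/3}+np^{1/3})$ and conjectured $O(n^{2/3}p^{2/3}+n)$. Recently, Chen, Chen, Tan and Yang [CCTY26] obtained $O(n^{8/9}p^{4/9})$ for $n^{1/2}\le p\le n$.

For $p\ge n$, the known upper and lower bounds have different shapes. Write $p=n^{2-\varepsilon}$. The upper bound spends $n^{\varepsilon/3}$ edges per demand, whereas (1) with $j=\lceil4/\varepsilon\rceil$ forces only $n^{\varepsilon^2/8-O(\varepsilon^3)}$. This quadratic exponent comes from the same trade-off as in Behrend's construction of progression-free sets [Beh46]. Our main result shows that the lower bound has the correct shape.

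**Theorem 1.** *Let $G$ be an $n$-vertex undirected unweighted graph and let $P$ consist of $p=n^{2-\varepsilon}$ pairs, where $0\le\varepsilon\le1$. Then $(G,P)$ has a distance preserver with $p\cdot n^{f(\varepsilon)+o(1)}$ edges, where*
$$f(\varepsilon)=\frac{\varepsilon^2}{2-\varepsilon+2\sqrt{1-\varepsilon+\varepsilon^2}}\le\frac{\varepsilon^2}{3}.$$
*Moreover, if $\varepsilon\to0$ and $\varepsilon\log^{1/5}n\to\infty$, then $p\cdot n^{(1/4+o(1))\varepsilon^2}$ edges suffice.*

In the latter range, $p\cdot n^{(1/8-o(1))\varepsilon^2}$ edges are necessary (Appendix A). The worst-case size in that range is therefore
$$p\cdot 2^{\Theta\left(\log^2(n^2/p)/\log n\right)}.$$
Our second theorem covers all values of $p$, as well as directed graphs.

**Theorem 2.** *For $0\le a\le 2$, any set of at most $n^a$ pairs in an $n$-vertex unweighted graph, directed or undirected, has a distance preserver with $n^{u(a)+o(1)}$ edges, where*
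$$u(a)=\frac a2+\frac75-\frac15\sqrt{9-5(a-1)^2}.$$

This exponent also has quadratic behavior, since $u(2-\varepsilon)=2-\varepsilon+\Theta(\varepsilon^2)$.

**Applications to additive spanners.** Combining Theorem 2 with a reduction from [CCTY26] gives sparser pairwise $+4$ spanners. For $n$ pairs, the bound drops from $O(n^{1.28})$ to $O(n^{1.267})$.

**Comparison with previous bounds.** Theorem 2 improves the bound of [CCTY26] throughout $n^{7/10}\le p\le n$. It is polynomially below the conjectured $n^{2/3}p^{2/3}$ for $34/41<a<2$. For directed unweighted graphs, the previous bounds were $O(np^{1/2})$ [CE06], $O(n+n^{2/3}p)$ [Bod21], and $\widetilde O(n+n^{5/6}p^{2/3})$ [HXX25]. The table lists the exponents of $n$, rounded, for $p=n^a$.

| $a$ | 0.75 | 1 | 1.25 | 1.5 | 1.75 |
|---|---|---|---|---|---|
| Previous, directed | 1.333 | 1.500 | 1.625 | 1.750 | 1.875 |
| Previous, undirected | 1.222 | 1.333 | 1.500 | 1.667 | 1.833 |
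| **New, directed** | 1.186 | 1.300 | 1.436 | 1.593 | 1.778 |
| **New, undirected** | 1.186 | 1.300 | 1.434 | 1.577 | 1.768 |
| **New, edge-disjoint paths** | 1.141 | 1.250 | 1.391 | 1.563 | 1.766 |
| Lower bound (1) | 1.100 | 1.200 | 1.353 | 1.541 | 1.759 |

We do not determine the constant between $1/8$ and $1/4$, and our bounds do not give the conjecture of [BVW21] for small $p$.

**Related Work.** Bodwin [Bod21] proved an undirected bound of $O(p+n^2/\mathrm{RS}(n))$, where $\mathrm{RS}$ is the Ruzsa–Szemerédi function. This is stronger than ours when $p$ is extremely close to $n^2$. The chain systems we use are the acyclic path systems of infinite bridge girth of Bodwin, Hoppenworth and Trabelsi [BHT23], who related them to reachability preservers. The bounds for them in [BHT23, BL25] have exponents linear in $\varepsilon$.

Our intervals are modeled on Macbeath regions in the cap coverings of Bárány and Larman [BL88]. The induction is a density increment; Pham and Zakharov [PZ24] use a geometric one for non-averaging sets. Measuring progress by the number of ancestors of a vertex is familiar from work on shortcuts [Fin18].

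**Organization.** Section 2 outlines the proof, and Section 3 states our bound on chain systems. Section 4 applies it to edge-disjoint paths, and Section 5 proves it. Sections 6 and 7 prove Theorems 1 and 2. Section 8 treats additive spanners.

## 2 Technical Overview

### Warm-up: the edge-disjoint case

Suppose that the demands have unique, edge-disjoint shortest paths of length $\ell$. Make one copy of the vertex set for each time step, with edges leading from each copy to the next. In the reachability order of this acyclic graph, every demand path is a chain that contains all points between its two ends. We show that a poset with such chains of length $\ell$, with $d$ of them through a typical point, has roughly at least
$$\min_{k>0}\ \ell^{k+2}d^{1+1/k}$$
points. In the following sketch, $n$ is the number of points.

**Step 1: Small intervals.** If $v$ lies slightly above a chain, then the interval from the bottom of the chain to $v$ is small. We find a scale $s$ at which many chain segments have $s$ such points $v$, called sinks, each spanning an interval of size $O(s)$.

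**Step 2: A dichotomy.** Write $n/s=M^{k+1}$. From a point of a segment, run a random walk that follows a chain for about $\ell/M$ points and then switches chains. If the walk tends to stay below a sink $v$, it is confined to a $1/M$ fraction of a small interval. This yields a much smaller system with shorter chains. Otherwise the segment runs near the boundary of the set of points below $v$. That boundary has only about $n/M$ points, which yields a smaller system with chains of almost full length and degree $d/M^k$.

**Step 3: Induction.** In either case, the inequality $n\ge\ell^{k+2}d^{1+1/k}$ passes from the smaller system to the larger one. We take small steps and choose the best $k$ at each step.

### Handling edge sharing: the general case

In general a demand may be responsible for only $\ell$ edges of a much longer path, and one copy per time step is then expensive. For directed graphs, we first shorten the paths by sampling. For undirected graphs, we avoid the copies by using the BFS levels of a vertex close to many demand paths, an idea that goes back to [BVW21].

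## 3 Preliminaries

Logarithms are base 2. The notations $\widetilde O$ and $\widetilde\Omega$ hide absolute powers of $\log n$. We discard demands whose endpoints coincide or are not connected.

**Minimal Distance Preservers.** A preserver $H$ is *minimal* if none of its edges can be removed. Each edge then lies on all shortest paths in $H$ of some demand. We choose one such demand as the *owner* of the edge. We also fix a shortest path $\pi(q)$ in $H$ for each demand $q$. If $H$ has $m$ edges, we write $\ell=m/p$ and $d=m/n$.

**Chain Systems.** In a poset, let ${\uparrow}x=\{y:y\succeq x\}$, ${\downarrow}x=\{y:y\preceq x\}$, and $[x,y]={\uparrow}x\cap{\downarrow}y$.

**Definition 3.** A *chain system* is a finite poset of *points* together with a family of nonempty chains such that:

1. every chain $C$ in the family is convex, meaning that $[x,y]\subseteq C$ for all $x,y\in C$;
2. two different members of the family share at most one point.

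If there are $n$ points, $p$ chains and $m$ point–chain incidences, the system has *length* $m/p$ and *degree* $m/n$.

A *segment* is a set of consecutive points of a chain. Both conditions survive restricting to a subset of the points, deleting chains, cutting chains into disjoint segments, and reversing the order.

**Theorem 4.** *Let $N$ be sufficiently large and put $\Lambda=\log N$. If a chain system has $n\le N$ points, length at least $2^\rho$, and degree at least $2^\gamma$, where $\rho,\gamma\ge1$, then*
$$\log n\ \ge\ 2\rho+\gamma+(2-\Lambda^{-1/20})\sqrt{\rho\gamma}-5\Lambda^{4/5}. \tag{2}$$

Outside Section 5, $n$ is the number of vertices of the graph, $\Lambda=\log n$, and
$$\xi=\Lambda^{-1/20}\sqrt{\rho\gamma}+\Lambda^{4/5}.$$

**Corollary 5.** *Let $\Lambda^{3/5}\le\rho,\gamma\le2\Lambda$ and $\nu\le3\Lambda$. If some chain system has $\widetilde O(2^\nu)$ points, length $\widetilde\Omega(2^\rho)$ and degree $\widetilde\Omega(2^\gamma)$, then*
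$$\nu\ge2\rho+\gamma+2\sqrt{\rho\gamma}-O(\xi).$$

*Proof.* Apply Theorem 4 with $N=n^4$. Decreasing $\rho$ and $\gamma$ by $O(\log\Lambda)$ decreases $\sqrt{\rho\gamma}$ by $O(\sqrt{\Lambda\log\Lambda})=O(\xi)$. ∎

**From Paths to Chains.** The next lemma is in the spirit of the reduction from reachability preservers in [BHT23].

**Lemma 6.** *Let $D$ be a directed acyclic graph with a family of paths. Suppose that each edge is assigned to at most one path, and that an edge assigned to $\pi$ lies on every path of $D$ with the same ends as $\pi$. Let $C_\pi$ be the set of heads of the edges assigned to $\pi$. Then the nonempty sets $C_\pi$ form a chain system on $V(D)$, in an order where $x\preceq y$ implies that $D$ has a path from $x$ to $y$.*

*Proof.* Draw an arc labeled $\pi$ between each two consecutive points of $C_\pi$, and order the vertices by reachability along arcs. Each such arc represents a subpath of $\pi$ whose last edge is assigned to $\pi$.

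Let $x\prec z$ lie in $C_\pi$, and consider any sequence of arcs from $x$ to $z$. Expand it into a path of $D$ and substitute that path for the $x$–$z$ part of $\pi$. The result is a path because $D$ is acyclic. It must enter $z$ through the edge assigned to $\pi$, so the last arc has label $\pi$. Repeating this argument backwards shows that the whole sequence follows $C_\pi$. Hence $C_\pi$ is convex, and no other chain contains both $x$ and $z$. ∎

## 4 Warm-up: the Edge-Disjoint Case

For edge-disjoint paths and $n^{2/3}\le p\le n$, the previous bound is $O(n^{5/6}p^{1/2})$ [CCTY26]. We prove the following stronger bound.

**Theorem 7.** *Let $H$ be a minimal preserver of $n^a$ pairs in a directed or undirected unweighted graph. If the paths $\pi(q)$ are edge-disjoint, then $H$ has at most $n^{1+a^2/4+o(1)}$ edges.*

The proof uses the standard time-expanded graph.

**Lemma 8.** *Suppose that a minimal preserver $H$ in a directed unweighted graph has $m$ edges and at most $p$ demands, all at distance at most $r$. Then some chain system has $2rn$ points, length at least $m/p$, and degree $m/(2n)$.*

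*Proof.* Let $D$ have vertex set $V\times\{0,\dots,2r-1\}$, with an edge $(x,t)\to(y,t+1)$ whenever $(x,y)\in E(H)$. For each demand $q$ and each $\tau\in\{0,\dots,r-1\}$, lift $\pi(q)$ to a path starting at time $\tau$. Assign to this lift its copies of the edges owned by $q$. No edge of $D$ is assigned twice.

A path of $D$ with the same ends as the lift projects to a shortest path for $q$. It therefore uses every edge owned by $q$, and at the same time as the lift does, since that time is determined by the distance from the source. Lemma 6 gives at most $pr$ chains with $mr$ incidences. ∎

*Proof of Theorem 7.* Every edge is owned by the demand whose path contains it. Thus each $\pi(q)$, and each of its subpaths, is the unique shortest path between its ends in $H$. Direct each edge along its path, and cut the paths into at most $2p$ pieces of at most $\lceil\ell\rceil$ edges. The resulting directed graph is a minimal preserver for the endpoints of these pieces.

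Fix $\zeta>0$ and suppose that $m\ge n^{1+a^2/4+\zeta}$. Then $\gamma=\log d$ and $\rho=\log\ell$ satisfy
$$\gamma\ge(a^2/4+\zeta)\Lambda,\qquad \rho\ge\big((1-a/2)^2+\zeta\big)\Lambda.$$
Hence $\rho+\gamma+2\sqrt{\rho\gamma}\ge(1+2\zeta)\Lambda$. On the other hand, Lemma 8 and Corollary 5 give $\Lambda+\rho\ge2\rho+\gamma+2\sqrt{\rho\gamma}-o(\Lambda)$. This is a contradiction for large $n$. ∎

## 5 Technical Lemmas

This section proves Theorem 4. Here $n,p,m,\ell,d$ denote the parameters of a chain system, $L$ is an integer with $2^L>n$, and all implied constants are absolute. Define
$$\phi(x)=|{\downarrow}x|.$$
This function takes values in $[1,n]$ and increases strictly along chains.

**Lemma 9 (Dichotomy).** *There is an absolute constant $c$ with the following property. Put $Q=cL^5$, and let $k>0$ and $K\ge2$. Suppose that $d\ge2$ and $\ell\ge QK^2$. Then for some $M$ with $(K/2)^{1/(k+1)}\le M\le K^2$, there is a chain system of one of two kinds:*

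- **(S)** *at most $Qn/M^{k+2}$ points, length at least $\ell/(QM)$, and degree at least $d/Q$;*
- **(T)** *at most $Qn/M^{k+1}$ points, length at least $\ell/Q$, and degree at least $d/(QM^k)$.*

Sections 5.1–5.4 prove this lemma, and Section 5.5 deduces Theorem 4.

### 5.1 Basic Tools

**Lemma 10.**

**(a)** *If $\ell\ge2$, then $d\le n$. If $d\ge2$, then $n\ge\ell^2/2$.*

**(b) Averaging.** *Suppose that chain systems with parameters $(n_i,p_i,m_i)$ satisfy $\sum m_i>0$, $\sum m_i\ge\alpha\sum p_i$, and $\sum m_i\ge\beta\sum n_i$. Then one of them has length at least $\alpha/2$ and degree at least $\beta/2$.*

**(c) Cleaning.** *One can delete points and chains, keeping at least $m/2$ incidences, so that every remaining point lies on at least $d/4$ chains and every remaining chain has at least $\ell/4$ points.*

**(d) Localization.** *If $|{\uparrow}x|\le s$ for all $x$, or $|{\downarrow}x|\le s$ for all $x$, then some chain system has at most $s$ points, length at least $\ell/(4L)$, and degree at least $d/(4L)$.*

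*Proof.* (a) If $\ell\ge2$, the chains contain $m-p\ge m/2$ distinct pairs of consecutive points, so $m\le n^2$. If $d\ge2$, counting ordered pairs of intersecting chains gives $p^2\ge nd(d-1)\ge nd^2/2$. Now substitute $p=nd/\ell$.

(b) The sum of the terms $m_i-\alpha p_i/2-\beta n_i/2$ is nonnegative, and terms with $m_i=0$ are nonpositive. So some term with $m_i>0$ is nonnegative.

(c) Repeatedly delete a point or chain that violates the condition. This removes at most $nd/4+p\ell/4=m/2$ incidences.

(d) By reversing the order, we may assume the first condition. For some $0\le j<L$, the set $X_j=\{z:2^j\le\phi(z)<2^{j+1}\}$ carries at least $m/L$ incidences. For each point $x$, restrict the system to $X_j\cap{\uparrow}x$, a set of at most $s$ points.

A point $z\in X_j$ occurs in exactly $\phi(z)$ of these restrictions. A chain occurs in a restriction exactly when its highest point in $X_j$ does. In total, the restrictions therefore have at least $2^jm/L$ incidences, at most $2^{j+1}n$ points, and at most $2^{j+1}p$ chains. Apply (b). ∎

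### 5.2 Segments with Many Sinks

**Lemma 11.** *Under the hypotheses of Lemma 9, either (S) holds with $M=K$, or there are an integer $s\in[n/K^{k+2},\,2n/K]$ and a family $\Sigma$ of segments with the following properties.*

1. *The segments form a chain system. They all have the same number $g=\Omega(\ell/L)$ of points, and $|\Sigma|g=\Omega(m/L^2)$.*
2. *Each $\sigma\in\Sigma$ has a set $Y_\sigma$ of exactly $s$ points, its sinks, such that every $v\in Y_\sigma$ satisfies*
$$v\succeq\max\sigma\qquad\text{and}\qquad|[\min\sigma,v]|\le4s.$$

*Proof.* Cut the chains into pieces of exactly $\ell_0=\lfloor\ell/2\rfloor$ points and discard the remainders. The number $p_0$ of pieces satisfies $m/2\le p_0\ell_0\le m$. By Lemma 10(a), $\ell_0\le n/K$.

Put $s^*=n/K^{k+2}$ and
$$R(x)=\{y\succeq x:\ \phi(y)\le\phi(x)+n/K\}.$$
Call $x$ *rich* if $|R(x)|\ge s^*$, and *poor* otherwise.

**Case 1: at least half of the incidences are at poor points.** Partition the poor points into at most $2K$ classes according to $\lceil K\phi(x)/n\rceil$. The restrictions to these classes have, in total, at least $m/4$ incidences, at most $n$ points, and at most $2Kp_0$ chains. By averaging, one has length $\Omega(\ell/K)$ and degree $\Omega(d)$. Within this class, the points above $x$ belong to $R(x)$, so there are fewer than $s^*$ of them. Localization gives (S) with $M=K$.

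**Case 2: at least half of the incidences are at rich points.** At least $p_0/3$ pieces then contain at least $\ell_0/4$ rich points. Fix such a piece $C$, and put $g=\lfloor\ell_0/(8L)\rfloor$. Let $w_0$ be its highest rich point, and let $w_0\succ w_1\succ\dots\succ w_L$ be spaced $g$ positions apart along $C$. Choose $R\subseteq R(w_0)$ of size $\lceil s^*\rceil$, and define
$$s_j=\max\Big\{|R|,\ \max_{y\in R}|[w_j,y]|\Big\}.$$

By convexity, a point of $[w_j,y]$ that is below $w_0$ belongs to $C$. Thus
$$[w_j,y]\subseteq C\cup({\downarrow}y\setminus{\downarrow}w_0),$$
and this set has at most $\ell_0+n/K\le2n/K$ points. It follows that $s^*\le s_0\le\dots\le s_L\le2n/K$. Since $2^L>n$, some $j<L$ satisfies $s_{j+1}\le2s_j$.

Let $\sigma$ consist of the $g$ consecutive points of $C$ starting at $w_{j+1}$. Let $Y_\sigma$ be a set attaining $s_j$, namely $R$ or an interval $[w_j,y]$ with $y\in R$. In either case, every $v\in Y_\sigma$ satisfies $v\succeq w_j$ and $|[w_{j+1},v]|\le s_{j+1}\le2s_j$.

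At least $p_0/(3L)$ of these segments have $s_j$ in the same dyadic range. Keep them, let $s$ be the smallest of their values $s_j$, and reduce each $Y_\sigma$ to size $s$. ∎

### 5.3 A Random Walk on Blocks

Suppose that the second outcome of Lemma 11 holds. Set
$$M=(n/s)^{1/(k+1)},\qquad I=|\Sigma|g,\qquad b=\lfloor g/M\rfloor,\qquad h=\lfloor b/(100L)\rfloor .$$
Then $M$ is in the range required by Lemma 9. For large enough $c$, we have $h\ge1$ and $h=\Omega(\ell/(L^2M))$.

**Blocks.** Cut each segment into *blocks* of $b$ consecutive points, discarding at most half of its points. The *span* of a block is the difference between the values of $\phi$ at its two ends. For some power of two $\eta$, the blocks with span in $[\eta,2\eta)$ carry at least $I/(2L)$ incidences.

Keep these blocks and apply cleaning to them. Call the resulting family $\mathcal B$, its point set $W$, and its number of incidences $J$. Write $\deg(x)$ for the number of blocks of $\mathcal B$ through $x$. Then
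$$J\ge\frac I{4L},\qquad \deg(x)\ge\delta:=\frac I{8Ln}=\Omega(d/L^3)\quad(x\in W),$$
and each block of $\mathcal B$ has between $b/4$ and $b$ points.

**The walk.** From $x\in W$, choose uniformly a block of $\mathcal B$ through $x$ and a number $i\in\{1,\dots,h\}$. Move to the $i$-th successor of $x$ in this block. If there is none, the walk dies. We run the walk for $L$ steps. Call $x$ *live* if the walk from $x$ survives with probability at least $3/4$.

**Lemma 12.**

**(a)** *Points that are not live carry at most $J/4$ incidences of $\mathcal B$.*

**(b)** *For every point $v$, there are at most $Ln/M$ points $x\in W\cap{\downarrow}v$ from which the walk moves to a point outside ${\downarrow}v$ with probability at least $1/4$.*

**(c)** *Suppose that the walk from some point survives and lies entirely in a set $Z$ with probability at least $1/2$. Then some chain system has at most $|Z|$ points, length at least $h/(4L)$, and degree at least $\delta/(8L)$.*

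*Proof.* Start with mass $\deg(x)$ at each $x\in W$. In one step, a point $y$ receives mass $1/h$ from each of at most $h$ predecessors in each of its blocks. By induction, the mass at $y$ never exceeds $\deg(y)$.

(a) Each step loses mass at most $h|\mathcal B|\le4hJ/b\le J/(25L)$. The total loss is at most $J/25$, so the points that are not live have initial mass at most $4J/25$.

(b) Each segment meets ${\downarrow}v$ in an initial portion. Hence at most one of its blocks has points both inside and outside ${\downarrow}v$, and only $h$ points of that block can leave ${\downarrow}v$ in one step. Over all $L$ steps, mass at most $Lh|\Sigma|$ leaves. Each point counted in (b) contributes at least $\delta/4$. Their number is therefore at most
$$\frac{4Lh|\Sigma|}{\delta}=\frac{32L^2hn}{g}\le\frac{Ln}M.$$

(c) Let $\psi_j(z)$ be the probability that the walk from $z$ makes $j$ steps with all its positions in $Z$. Put
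$$Z_j=\{z\in Z\cap W:\ \psi_j(z)\ge j/(2L)\}.$$
Then $Z_0\supseteq\dots\supseteq Z_L\ne\varnothing$, so $|Z_j|\le2|Z_{j+1}|$ for some $j<L$.

For $z\in Z_{j+1}$, conditioning on the first step gives
$$\frac{j+1}{2L}\le\psi_{j+1}(z)\le\Pr[\text{the first step lands in }Z_j]+\frac j{2L}.$$
Thus the first step lands in $Z_j$ with probability at least $1/(2L)$. Consequently, at least a $1/(4L)$ fraction of the blocks through $z$ have at least $h/(4L)$ points in $Z_j$.

Keep all blocks with that many points in $Z_j$, and restrict them to $Z_j$. They have at least $|Z_{j+1}|\delta/(4L)\ge|Z_j|\delta/(8L)$ incidences. ∎

### 5.4 Proof of Lemma 9

Put $s'=256L^2s/M=256L^2n/M^{k+2}$. If the hypothesis of Lemma 12(c) holds for a set of at most $s'$ points, we obtain (S). Assume that it holds for no such set. We will obtain (T).

**Light blocks.** Fix $\sigma\in\Sigma$ and $v\in Y_\sigma$. For each block $B\in\mathcal B$ of $\sigma$, let $t_B$ be the value of $\phi$ at its lowest point before cleaning, and define
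$$Z_B=\{z\in[\min\sigma,v]:\ t_B\le\phi(z)<t_B+2(L+1)\eta\}.$$
The values $t_B$ are at least $\eta$ apart, so each point belongs to at most $2(L+1)$ of these sets. Hence $\sum_B|Z_B|\le16Ls$.

Call $B$ *light* for $(\sigma,v)$ if $|Z_B|\le s'$. At most $16Ls/s'=M/(16L)$ blocks of $\sigma$ are not light, and they contain at most $g/(16L)$ points.

Consider the triples $(\sigma,v,x)$ in which $v\in Y_\sigma$ and $x$ lies in a block $B\in\mathcal B$ of $\sigma$. There are $sJ$ such triples. Call one *good* if $x$ is live and $B$ is light. At most $sJ/4$ triples fail the first condition, and at most $sI/(16L)\le sJ/4$ fail the second. At least $sJ/2$ triples are therefore good.

**Good triples lie near the boundary.** Take a good triple. The walk from $x$ only moves upward, and each step increases $\phi$ by less than $2\eta$. If it survives and stays in ${\downarrow}v$, it therefore stays in $Z_B$. By our assumption, this has probability less than $1/2$. Since $x$ is live, the walk leaves ${\downarrow}v$ with probability at least $1/4$. Thus $x$ belongs to
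$$T_v=\big\{x\in W\cap{\downarrow}v:\ |[x,v]|\le4s,\ \ \Pr[\text{the walk from $x$ leaves }{\downarrow}v]\ge\tfrac14\big\}.$$
By Lemma 12(b), $|T_v|\le Ln/M$.

**Choosing a sink.** For each point $v$, form the system on $T_v$ whose chains are the nonempty sets $\sigma\cap T_v$ with $v\in Y_\sigma$. In total these systems have at least $sJ/2\ge sI/(8L)$ incidences, at most $s|\Sigma|$ chains, and at most $Ln^2/M$ points. By averaging, one has length at least $g/(16L)=\Omega(\ell/L^2)$ and degree at least
$$\frac{sIM}{16L^2n^2}=\Omega\Big(\frac{d}{L^4M^k}\Big).$$
In this system, all points above $x$ lie in $[x,v]$, so there are at most $4s=4n/M^{k+1}$ of them. Localization now gives (T). ∎

### 5.5 Closing the Induction

*Proof of Theorem 4.* Take a counterexample with the fewest points. The right side of (2) increases in both variables, so we may set $\rho=\log\ell$ and $\gamma=\log d$. Both are at most $\Lambda$.

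If $\rho\le\Lambda^{3/5}$, then (2) follows from $\log n\ge\gamma$. If $\gamma\le\Lambda^{3/5}$, it follows from $\log n\ge2\rho-1$. Both inequalities hold by Lemma 10(a), so $\rho,\gamma>\Lambda^{3/5}$.

Apply Lemma 9 with
$$k=\sqrt{\gamma/\rho}\in[\Lambda^{-1/5},\Lambda^{1/5}],\qquad \log K=\Lambda^{1/2},\qquad L=\lfloor\Lambda\rfloor+1 .$$
Write $\mu=\log M$ and $q=\log Q=O(\log\Lambda)$. Define
$$(\rho',\gamma',\Delta)=\begin{cases}(\rho-\mu-q,\ \ \gamma-q,\ \ k\mu)&\text{in case (S)},\\ (\rho-q,\ \ \gamma-k\mu-q,\ \ \mu)&\text{in case (T)}.\end{cases}$$
The new system has length at least $2^{\rho'}$ and degree at least $2^{\gamma'}$. Its number of points $n'$ is less than $n$, since $(k+1)\mu\ge\Lambda^{1/2}-1>q$. In both cases,
$$\log n-2\rho-\gamma\ \ge\ \log n'-2\rho'-\gamma'+\Delta-4q. \tag{3}$$
The lower bound on $M$ also gives
$$\Delta\ge\frac{\min\{1,k\}}{k+1}\,(\Lambda^{1/2}-1)=\Omega(\Lambda^{3/10}).$$

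Let $z=(\rho-\rho')/\rho+(\gamma-\gamma')/\gamma$. Since $\mu\le2\Lambda^{1/2}$, we have $z=O(\Lambda^{-1/10})$. In particular $\rho',\gamma'\ge1$, so the smaller system satisfies (2). By the choice of $k$,
$$z\sqrt{\rho\gamma}=\Delta+q(k+1/k).$$

Put $\alpha=\Lambda^{-1/20}$. Using $\rho'\gamma'\ge(1-z)\rho\gamma$, $\sqrt{1-z}\ge1-z(1+z)/2$, and $z\le\alpha/4$, we obtain
$$(2-\alpha)\big(\sqrt{\rho\gamma}-\sqrt{\rho'\gamma'}\big)\le(1-\alpha/4)\big(\Delta+q(k+1/k)\big).$$
Combining this with (3) and with (2) for the smaller system yields
$$\log n-2\rho-\gamma\ \ge\ (2-\alpha)\sqrt{\rho\gamma}-5\Lambda^{4/5}+\frac{\alpha\Delta}4-q(4+k+1/k).$$
Now $\alpha\Delta=\Omega(\Lambda^{1/4})$, while $q(4+k+1/k)=O(\Lambda^{1/5}\log\Lambda)$. So the original system satisfies (2), a contradiction. ∎

## 6 Proof of Theorem 1

Let $H$ be a minimal preserver with $m$ edges in an undirected unweighted graph. Recall that $\ell=m/p$ and $d=m/n$, and put $L=\lfloor\log n\rfloor+1$. All distances in this section are measured in $H$.

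### 6.1 Extracting a Chain System

**Lemma 13.** *If $\ell\ge16(L+1)$, then for some $s$ with $\widetilde\Omega(\ell d)\le s\le n$, there is a chain system with at most $4s$ points, length $\widetilde\Omega(\ell)$, and degree $\widetilde\Omega(ds/n)$.*

*Proof.* **Grouping the edges.** Orient each edge along the path $\pi(q)$ of its owner. At least $m/2$ edges have a head of degree at least $d/2$ in $H$. Put $g=\lfloor\ell/(4(L+1))\rfloor\ge4$. For each demand, divide its owned edges of this kind into groups of $(L+1)g$, in their order along its path. The remainders contain at most $m/4$ edges, so there are at least $p$ groups.

**Choosing a root.** Fix a group. Let $w_0$ be the tail of its first edge, and let $w_j$ be the head of its $(jg)$-th edge, for $1\le j\le L+1$. Define
$$Z_j=\{z:\ \operatorname{dist}(w_0,z)+\operatorname{dist}(z,w_j)\le\operatorname{dist}(w_0,w_j)+2\}.$$
These sets increase with $j$. The set $Z_1$ contains all neighbors of the first $g$ heads. A vertex is adjacent to at most three vertices of a shortest path, so $|Z_1|\ge gd/6$.

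Choose $j\le L$ with $|Z_{j+1}|\le2|Z_j|$, separately for each group. For some $s$ with $gd/6\le s\le n$, at least $p/L$ groups have $s\le|Z_j|\le2s$. Some vertex $x$ lies in $Z_j$ for at least $ps/(Ln)$ of them. Keep only these groups.

**Passing to BFS levels.** Let $D$ consist of the edges of $H$ between consecutive BFS levels from $x$, directed away from $x$. For a remaining group, $x\in Z_j$ implies
$$\operatorname{dist}(x,w_{j+1})\ge\operatorname{dist}(w_0,w_{j+1})-\operatorname{dist}(w_0,x)\ge\operatorname{dist}(x,w_j)+\operatorname{dist}(w_j,w_{j+1})-2.$$
So at most two edges of the demand path between $w_j$ and $w_{j+1}$ fail to increase the distance from $x$. Removing them leaves at most three paths of $D$. Select one containing at least $(g-2)/3$ edges of the group, and assign those edges to it.

Any path of $D$ with the same ends as the selected path has the same length. Substituting it into $\pi(q)$ gives a shortest path for $q$, so it must contain the assigned edges. Lemma 6 therefore applies. Restrict the resulting system to the points that lie on its chains. It has length $\Omega(g)=\widetilde\Omega(\ell)$ and degree $\Omega(psg/(Ln^2))=\widetilde\Omega(ds/n)$.

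**Localizing.** Let $y$ lie on the chain of some group, and let $z\preceq y$. Then $\operatorname{dist}(x,z)+\operatorname{dist}(z,y)=\operatorname{dist}(x,y)$. Since $y$ lies between $w_j$ and $w_{j+1}$ on a shortest path,
$$\begin{aligned}
\operatorname{dist}(w_0,z)+\operatorname{dist}(z,w_{j+1})
&\le\operatorname{dist}(w_0,x)+\operatorname{dist}(x,y)+\operatorname{dist}(y,w_{j+1})\\
&\le\operatorname{dist}(w_0,x)+\operatorname{dist}(x,w_j)+\operatorname{dist}(w_j,w_{j+1})\\
&\le\operatorname{dist}(w_0,w_{j+1})+2.
\end{aligned}$$
Hence ${\downarrow}y\subseteq Z_{j+1}$, and $|{\downarrow}y|\le4s$. Apply Lemma 10(d). ∎

### 6.2 Completing the Proof

**Lemma 14.** *If $\rho=\log\ell$ and $\gamma=\log d$ are nonnegative, then*
$$\Lambda\ge\gamma+2\sqrt{\rho\gamma}-O(\xi).$$

*Proof.* If $\rho<\Lambda^{3/5}$, the claim follows from $\gamma\le\Lambda$. We may therefore apply Lemma 13. We may also assume that $\Lambda<\gamma+2\sqrt{\rho\gamma}-2\Lambda^{3/5}$, since otherwise we are done.

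Put $\gamma'=\log(ds/n)\le\gamma$. The lower bound on $s$ gives
$$\gamma'\ge2\gamma+\rho-\Lambda-O(\log\Lambda)\ge(\sqrt\gamma-\sqrt\rho)^2+\Lambda^{3/5}.$$
By Corollary 5, $\log s\ge2\rho+\gamma'+2\sqrt{\rho\gamma'}-O(\xi)$. Substituting $\log s-\gamma'=\Lambda-\gamma$ and $\sqrt{\gamma'}\ge\sqrt\gamma-\sqrt\rho$ proves the claim. ∎

*Proof of Theorem 1.* We may assume that $m\ge p\ge n$. Since $\gamma=\rho+(1-\varepsilon)\Lambda$, Lemma 14 gives
$$\varepsilon\Lambda\ge\rho+2\sqrt{\rho\gamma}-O(\xi). \tag{4}$$
The function $x\mapsto x+2\sqrt{x(x+1-\varepsilon)}$ has slope at least one. It equals $\varepsilon$ at the nonnegative root of $3x^2+(4-2\varepsilon)x=\varepsilon^2$, which is $f(\varepsilon)$. As $\xi=o(\Lambda)$, we conclude that $\rho\le(f(\varepsilon)+o(1))\Lambda$. The inequality $f(\varepsilon)\le\varepsilon^2/3$ follows from $4(1-\varepsilon+\varepsilon^2)\ge(1+\varepsilon)^2$.

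For the last assertion, we have $\Lambda^{4/5}=o(\varepsilon\Lambda)$ and $\gamma\ge(1-o(1))\Lambda$. Thus (4) gives $(1+o(1))\varepsilon\Lambda\ge2\sqrt{\rho\Lambda}$, that is, $\rho\le(1/4+o(1))\varepsilon^2\Lambda$. ∎

## 7 Directed Graphs

We first shorten the demands by the standard sampling argument of [UY91].

**Lemma 15.** *Any set of at most $p\le n^2$ demands can be replaced by at most $6p$ demands, each at distance $\widetilde O(n/\sqrt p)$, so that a preserver of the new demands also preserves the original ones.*

*Proof.* Fix a shortest path for each demand, and put $r=\lceil4n\ln n/\sqrt p\rceil$. Sample $\lceil\sqrt p\rceil$ vertices uniformly and independently. The chosen paths have at most $n^3$ subpaths with exactly $r$ vertices. Each avoids the sample with probability at most $n^{-4}$, so some sample meets them all.

Cut the paths at the sampled vertices, and take the endpoints of the pieces as the new demands. Each piece has length at most $r$, and there are at most $2p+\lceil\sqrt p\rceil^2\le6p$ distinct pairs. ∎

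*Proof of Theorem 2.* Replacing each undirected edge by two arcs reduces to the directed case. Put $p=n^a$, apply Lemma 15, and take a minimal preserver of the new demands, with $m$ edges.

Set $\rho_0=u(a)-a$, $\gamma_0=u(a)-1$, and $S=\sqrt{9-5(a-1)^2}\in[2,3]$. Direct calculation gives
$$\rho_0+\gamma_0=\frac{9-2S}5,\qquad\rho_0\gamma_0=\frac{9(S-2)^2}{100}.$$
Hence $\rho_0,\gamma_0\ge0$ and $\rho_0+\gamma_0+\frac43\sqrt{\rho_0\gamma_0}=1$.

Suppose that $m\ge n^{u(a)+\zeta}$ for a fixed $\zeta>0$. Then $\rho=\log(m/p)\ge(\rho_0+\zeta)\Lambda$ and $\gamma=\log(m/n)\ge(\gamma_0+\zeta)\Lambda$. Lemma 8 gives a chain system with $\widetilde O(n^2/\sqrt p)$ points. Since $\log p=\Lambda+\gamma-\rho$, Corollary 5 yields
$$\tfrac32\Lambda+\tfrac12(\rho-\gamma)\ge2\rho+\gamma+2\sqrt{\rho\gamma}-o(\Lambda).$$
Equivalently, $\rho+\gamma+\frac43\sqrt{\rho\gamma}\le(1+o(1))\Lambda$. But the left side is at least $(1+2\zeta)\Lambda$, a contradiction for large $n$. ∎

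## 8 Pairwise Additive $+4$ Spanners

A pairwise $+4$ spanner preserves each demanded distance up to additive error four. We use part (ii) of the sampling reduction of [CCTY26]. It states that for an undirected unweighted graph, $p$ demands, and any $d\ge1$, there are a subgraph $J_0$ with $O(nd)$ edges and a set $R$ of at most $p/d^2$ vertices with the following property. Together with any distance preserver for $R\times R$, the subgraph $J_0$ has additive error at most four on at least half of the demands.

**Corollary 16.** *Let $\delta\ge0$ satisfy $0\le2a-4\delta\le2$ and $u(2a-4\delta)\le1+\delta$. Then any $n^a$ pairs in an undirected unweighted graph have a pairwise $+4$ spanner with $n^{1+\delta+o(1)}$ edges.*

*Proof.* Apply the reduction with $d=n^\delta$, and preserve the at most $n^{2a-4\delta}$ pairs in $R\times R$ using Theorem 2. Repeat on the unsatisfied demands for $O(\log n)$ rounds and take the union. ∎

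For $a=1$, we may take $\delta=(25-2\sqrt{19})/61<0.267$.

## A Remaining Proofs

The following construction is known [Beh46, CE06]. We include the calculation because its dimension grows with $n$.

**Proposition 17.** *Suppose that $\varepsilon\to0$ and $\varepsilon\log^{1/5}n\to\infty$. Some undirected unweighted graph on $n$ vertices has $p=n^{2-\varepsilon}$ pairs for which every preserver has at least $p\cdot n^{(1/8-o(1))\varepsilon^2}$ edges.*

*Proof.* Fix $0<\zeta<1$, and put
$$t=\varepsilon\Lambda,\qquad j=\lceil4/\varepsilon\rceil,\qquad\ell=\lfloor n^{(1-\zeta)\varepsilon^2/8}\rfloor.$$
Let $s$ be the largest integer with $(\ell+1)(2\ell s)^j\le n$. Both $j$ and $\log\ell$ are $o(t)$, so
$$\log s=(1/4+o(1))t,\qquad j\log(2\ell s)=\Lambda-o(t).$$
By the pigeonhole principle, some sphere centered at the origin contains a set $A$ of at least $s^{j-2}/j$ points of $\{1,\dots,s\}^j$.

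Take layers $0,\dots,\ell$, each a copy of $\{1,\dots,2\ell s\}^j$, and add isolated vertices to reach $n$ vertices. For each $x\in\{1,\dots,\ell s\}^j$ and $a\in A$, add the path that visits $x+ia$ in layer $i$. These paths are edge-disjoint. Each is the unique shortest path between its ends, because $a_1+\dots+a_\ell=\ell a$ has only the constant solution on a sphere.

The logarithm of the number of paths is at least
$$2j\log(2\ell s)-j\log\ell-2\log s-O(j)\ \ge\ 2\Lambda-(1-\zeta/2)t-o(t)\ \ge\ \log p .$$
Choose the endpoints of any $p$ of the paths as demands. Every preserver then has at least $p\ell$ edges. Since $\zeta$ was arbitrary, the proposition follows. ∎
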